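\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rtr}{\rho^*_{\mathrm{tr}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Travelling waves and energy minimizers for the\\ KP-I equation on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

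\begin{abstract}
We determine the minimizers with prescribed $L^2$-norm of the energy of the KP-I equation on $\R\times\T$. They are the KdV line solitons up to an explicit mass, and the Zaitsev solitons above it. In particular, the Zaitsev solitons are orbitally stable for every speed.

First we classify all finite energy travelling waves with positive speed: each one is given by an explicit Gram determinant. Next we deduce that the minimizers are the waves of least mass for their speed. Finally we turn to $\R\times\T^2$, where the problem is mass-supercritical. Using the method of Pierotti, Verzini and Yu for the nonlinear Schr\"odinger equation, we show that the same functions are local minimizers when the second circle is short.
\end{abstract}
\noindent
{\footnotesize \textbf{AMS-Subject Classification}. 35Q53, 35C07; 37K45, 35A15.}\\
{\footnotesize \textbf{Keywords}. Normalized solutions, Kadomtsev--Petviashvili equation, Zaitsev solitons, orbital stability.}

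\section{Introduction}

Let $\T=\R/2\pi\Z$ and consider the KP-I equation
\begin{equation}\label{eq:KP}
(u_t+u_{xxx}+6uu_x)_x=3u_{yy},\qquad (x,y)\in\R\times\T .
\end{equation}
Any other period reduces to this one by scaling. The energy space $X$ consists of the real functions $u\in L^2(\R\times\T)$ such that $u_x\in L^2$ and $u_y=v_x$ for some $v\in L^2$. This $v$ is unique and is denoted by $\partial_x^{-1}u_y$. We set
\[
D(u)=\frac12\|u_x\|_2^2+\frac32\|\partial_x^{-1}u_y\|_2^2,\qquad
\|u\|_X^2=\|u\|_2^2+2D(u),\qquad E(u)=D(u)-\int u^3 .
\]
Robert \cite{Robert} proved that \eqref{eq:KP} is globally well posed in $X$, with conservation of $E$ and of the $L^2$-norm.

A \emph{travelling wave} with speed $c>0$ is a function $u\in X$ such that
\begin{equation}\label{eq:TW}
(u_{xx}+3u^2-cu)_{xx}=3u_{yy},
\end{equation}
that is, a critical point of $E+\frac c2\|\cdot\|_2^2$. We always write $\kappa=\sqrt c/2$. Two families of travelling waves are classical. The first is the line soliton
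\[
Q_c(x)=2\kappa^2\sech^2(\kappa x),\qquad c>0 .
\]
The second, found by Zaitsev \cite{Zaitsev}, branches off it at $c=4$:
\[
Z_c(x,y)=2\partial_x^2\log\left(\cosh\delta x+\sqrt{1-\delta^4}\,\cos y\right),\qquad c=\frac3{\delta^2}+\delta^2,\quad 0<\delta<1 .
\]
In our normalization, the known stability results are the following.

\begin{theorem}[\cite{RT,Robert,Yamazaki}]\label{thm:known}
With respect to the flow of \eqref{eq:KP}:
\begin{enumerate}
\item $Q_c$ is orbitally stable for $c<4$ and unstable for $c>4$.
\item $Q_4$ is orbitally stable, and so is $Z_c$ for $c>4$ close enough to $4$.
\end{enumerate}
\end{theorem}

These results rest on an analysis near the line soliton. To our knowledge, it has remained open which other travelling waves exist, whether $Z_c$ is stable for all $c>4$, and which functions achieve
\begin{equation}\label{eq:Krho}
K_\rho:=\inf\{E(u):u\in S_\rho\},\qquad S_\rho=\{u\in X:\|u\|_2=\rho\}.
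\end{equation}

For the nonlinear Schr\"odinger equation on $\R^N\times M$, with $M$ compact, the analogue of \eqref{eq:Krho} was studied by Terracini, Tzvetkov and Visciglia \cite{TTV}. They found a mass threshold below which the minimizers are constant along $M$, and above which they are not. Pierotti, Verzini and Yu \cite{PVY} carried this picture over to mass-supercritical powers, for which the energy is unbounded below. Their idea is to minimize under a bound on the ratio between kinetic energy and mass. Within this bound, a large coefficient in front of the transverse derivatives forces the minimizers to be those of a lower dimensional problem. In both papers the threshold is not explicit, and the minimizers above it are not identified.

Here we carry out this programme for KP-I, and we obtain explicit answers. The supercritical product is $\R\times\T^2$, and the lower dimensional problem is \eqref{eq:Krho}, which we have to solve first. Let
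\[
W_c=\begin{cases}Q_c&\text{if }c\le4,\\ Z_c&\text{if }c>4,\end{cases}
\qquad
\rho(c)^2:=\|W_c\|_2^2=\begin{cases}\frac{4\pi}{3}c^{3/2}&\text{if }c\le4,\\[2pt] \frac{8\pi}{3}\left(3\delta^{-1}+\delta^3\right)&\text{if }c>4.\end{cases}
\]
The map $c\mapsto\rho(c)$ is an increasing bijection of $(0,\infty)$, and we call $c(\rho)$ its inverse. Our main results are as follows.

\begin{theorem}\label{thm:main}
Let $\rtr=\sqrt{32\pi/3}$, $\rho>0$ and $c=c(\rho)$.
\begin{enumerate}
\item\label{main1} $K_\rho$ is finite and achieved. If $\|u_j\|_2\to\rho$ and $E(u_j)\to K_\rho$, then $(u_j)_j$ is relatively compact in $X$, up to translations.
\item\label{main2} If $\rho\le\rtr$, the minimizers are exactly the translates of $Q_c$, and $K_\rho=-\frac{2\pi}5c^{5/2}$.
\item\label{main3} If $\rho>\rtr$, the minimizers are exactly the translates of $Z_c$, and $K_\rho=-4\pi\left(\delta^{-3}+2\delta+\frac15\delta^5\right)$.
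\end{enumerate}
\end{theorem}

\begin{corollary}\label{coro:stab}
For every $c>0$ and $\varepsilon>0$ there exists $\varepsilon'>0$ such that, if $\|u(0)-W_c\|_X<\varepsilon'$, then the solution of \eqref{eq:KP} satisfies
\[
\sup_{t\in\R}\ \inf_{(x_0,y_0)}\|u(t)-W_c(\cdot-x_0,\cdot-y_0)\|_X<\varepsilon .
\]
In particular, every Zaitsev soliton is orbitally stable.
\end{corollary}

Theorem \ref{thm:main} is deduced from a description of all the solutions of \eqref{eq:TW}. Let
\[
\cN_c=\{0\}\cup\{n\in\Z:1\le n<c/4\},\qquad e_z(x,y)=e^{zx+iz^2y}.
\]
We put $\delta_0=a_0=\kappa$ and $b_0=0$. For $n\in\cN_c\setminus\{0\}$, let $\delta_n$ be the root in $(0,\kappa)$ of $\delta^4-c\delta^2+3n^2=0$, and let
\[
a_n=\frac12\left(\frac n{\delta_n}+\delta_n\right),\qquad b_n=\frac12\left(\frac n{\delta_n}-\delta_n\right).
\]
Given $J\subset\cN_c$ and nonzero complex numbers $\beta_j$, $j\in J$, we define
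\begin{equation}\label{eq:Theta}
\chi_0=\beta_0e_{-\kappa},\qquad \chi_n=e_{-a_n}+\beta_ne_{-b_n},\qquad
\Theta=P_0+\left(\int_x^\infty\chi_j\overline{\chi_k}\,ds\right)_{j,k\in J}.
\end{equation}
Here the matrix $P_0$ has entry $1$ at $j=k=0$, if $0\in J$, and all its other entries vanish.

\begin{theorem}\label{thm:class}
Let $c>0$. The nonzero travelling waves with speed $c$ are exactly the functions
\[
u=2\partial_x^2\log\det\Theta,
\]
with $\Theta$ as in \eqref{eq:Theta} and $J\neq\emptyset$. Their mass is
\begin{equation}\label{eq:mass}
\|u\|_2^2=\frac{8\pi c}{3}\sum_{j\in J}\delta_j .
\end{equation}
In particular, for $c\le4$ every nonzero travelling wave is a translate of $Q_c$.
\end{theorem}

\begin{remark}\label{rmk:credit}
The closest earlier work concerns the plane. Liu and Wei \cite{LW} proved that the KP-I lump is nondegenerate, has Morse index one and is stable. On the way they studied the linearization at $Z_c$, which gives local information only. Liu, Wei and Yang \cite{LWY} classified the lump-type waves in $\R^2$ and identified the ground state. From them we take the idea of treating \eqref{eq:TW} as a Boussinesq equation and using its third order Lax operator, for which see also \cite{DTT}. We do not solve an inverse scattering problem: periodicity in $y$ makes the transmission coefficient rational, and one binary Darboux transformation \cite{MS} then reduces $u$ to zero.

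That Gram determinants solve KP-I is well known, see e.g. \cite{MS,LGZZ}. What is new in Theorem \ref{thm:class} is that there are no other travelling waves.
\end{remark}

\begin{remark}\label{rmk:sobolev}
Theorem \ref{thm:main} gives the sharp anisotropic Sobolev inequality on the cylinder. Let $d(c)=E(W_c)+\frac c2\rho(c)^2$. For $u\in X$ with $\int u^3>0$,
\[
54\,d(c)\left(\int u^3\right)^2\le\left(2D(u)+c\|u\|_2^2\right)^3,
\]
with equality only for multiples of translates of $W_c$. To see this, maximize $E(tu)+\frac c2\|tu\|_2^2$ over $t>0$, and compare with the value of $t$ for which $\|tu\|_2=\rho(c)$.
\end{remark}

We come to the three dimensional equation on $\R\times\T^2$,
\begin{equation}\label{eq:KP3}
(u_t+u_{xxx}+6uu_x)_x=3\left(u_{y_1y_1}+\nu u_{y_2y_2}\right),\qquad\nu>0,
\end{equation}
where large $\nu$ corresponds to a short second circle. We give this circle unit measure, and we define $X$ and $S_\rho$ as before, with
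\[
D_\nu(u)=\frac12\|u_x\|_2^2+\frac32\|\partial_x^{-1}u_{y_1}\|_2^2+\frac{3\nu}2\|\partial_x^{-1}u_{y_2}\|_2^2,\qquad E_\nu(u)=D_\nu(u)-\int u^3 .
\]
Now $E_\nu$ is unbounded below on every $S_\rho$. Following \cite{PVY}, we consider
\[
m_{\rho,\nu}:=\inf\{E_\nu(u):u\in S_\rho,\ D_\nu(u)<t^*\rho^2\}.
\]

\begin{theorem}\label{thm:local}
For every $R>0$ there exist $t^*,\nu^*>0$ such that, for $\nu\ge\nu^*$ and $0<\rho\le R$:
\begin{enumerate}
\item $m_{\rho,\nu}=K_\rho<\inf\{E_\nu(u):u\in S_\rho,\ D_\nu(u)=t^*\rho^2\}$, and minimizing sequences are relatively compact up to translations.
\item The minimizers are exactly the translates of $W_{c(\rho)}(x,y_1)$. Thus they are constant along $\T^2$ if and only if $\rho\le\rtr$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:nu}
Some lower bound on $\nu$ is needed, although we do not find the sharp one. As in \cite{PVY}, test the second variation of $E_\nu+\frac c2\|\cdot\|_2^2$ at $W_c$ with $f(x,y_1)\cos y_2$. We get one half of
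\[
2D(f)+c\|f\|_2^2-6\int W_cf^2+3\nu\|\partial_x^{-1}f\|_2^2 .
\]
For $f=W_c$ the first three terms add up to $-3\int W_c^3<0$. Taking $f$ close to $W_c$, with $\partial_x^{-1}f\in L^2$, we see that $W_c$ is not a local minimizer for small $\nu$.
\end{remark}

\begin{remark}
Theorem \ref{thm:local} yields stability for \eqref{eq:KP3} only in a conditional sense, namely for solutions that are continuous in $X$ and conserve mass and energy. Also, we do not discuss speeds $c\le0$, which never occur for minimizers.
\end{remark}

The paper is organized in this way. Section \ref{sec:prelim} collects preliminary facts, and Section \ref{sec:exist} proves part \ref{main1} of Theorem \ref{thm:main}. In Section \ref{sec:T} we compute the transmission coefficient of a travelling wave, which we use in Section \ref{sec:class} to prove Theorem \ref{thm:class}. Section \ref{sec:ident} completes the proof of Theorem \ref{thm:main}, and Section \ref{sec:local} contains that of Theorem \ref{thm:local}.

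\section{Preliminary results}\label{sec:prelim}

We begin with a Gagliardo--Nirenberg inequality on $\R\times\T^k$, $k=1,2$. Let $(\xi,n)$ be the Fourier variables, and let $N(u)$ be the $L^2$-norm of $(1+\xi^2+|n|)^{1/2}\hat u$. Since $2|n|\le\xi^2+|n|^2/\xi^2$, we have $N(u)\le C\|u\|_X$.

\begin{lemma}
If $\theta=(1+2k)\left(\frac12-\frac1q\right)\in(0,1)$, then
\begin{equation}\label{eq:GN}
\|u\|_q\le C\|u\|_2^{1-\theta}N(u)^\theta .
\end{equation}
\end{lemma}
\begin{proof}
Let $u_j$ be the part of $u$ with frequencies in $\{4^j\le1+\xi^2+|n|<4^{j+1}\}$. This set has measure at most $C2^{j(1+2k)}$. By the Hausdorff--Young and H\"older inequalities,
\[
\|u_j\|_q\le C2^{j\theta}\min\{\|u\|_2,2^{-j}N(u)\},
\]
and we sum over $j\ge0$.
\end{proof}

Until Section \ref{sec:local} we take $k=1$, so that $q=3$ and $q=4$ are admissible, with $\theta=\frac12$ and $\theta=\frac34$. The decay argument in the next lemma is of a standard type, see \cite{BL}.

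\begin{lemma}\label{lem:decay}
Let $u$ be a travelling wave and $v=\partial_x^{-1}u_y$. Then $u$ and $v$ are smooth, and there is $\eta>0$ such that they are $O(e^{-\eta|x|})$ together with all their derivatives. Moreover
\begin{equation}\label{eq:sys}
v_x=u_y,\qquad (u_{xx}+3u^2-cu)_x=3v_y,
\end{equation}
and
\begin{equation}\label{eq:mean}
3\int_{\R\times\T}u^2=c\int_{\R\times\T}u .
\end{equation}
\end{lemma}
\begin{proof}
We have $u^2\in L^2$ and
\[
\hat u=3\sigma\,\widehat{u^2},\qquad \sigma(\xi,n)=\frac{\xi^2}{\xi^4+c\xi^2+3n^2}\le\frac{C}{1+\xi^2+|n|}.
\]
The Sobolev space with weight $(1+\xi^2+|n|)^{s/2}$ is an algebra for $s>3/2$. Our $u$ belongs to it for $s=2$, hence for all $s$ by iteration. Since $n\sigma/\xi$ is bounded, both $u$ and $v$ are in $H^\infty$, and \eqref{eq:sys} follows.

For some $\eta_1>0$, the function $\sigma(\cdot,n)$ is analytic in $|\im\xi|\le\eta_1$ and is bounded there by $C/(1+|\xi|^2)$, uniformly in $n$. Its inverse Fourier transform is thus bounded by $Ce^{-\eta_1|x|}$. So $h(x)=\|u(x,\cdot)\|_{L^2(\T)}$ satisfies
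\[
h(x)\le C\int_\R e^{-\eta_1|x-s|}\|u(s,\cdot)\|_\infty h(s)\,ds,
\]
where $\|u(s,\cdot)\|_\infty\to0$ as $|s|\to\infty$. Multiply by $\omega_j=\min\{e^{\eta_1|x|/2},j\}$, and note that $\omega_j(x)\le e^{\eta_1|x-s|/2}\omega_j(s)$. Splitting the integral at a large value of $|s|$, we get $\sup\omega_jh\le C+\frac12\sup\omega_jh$, with $C$ independent of $j$. Hence $h$ decays exponentially. Interpolation with the $H^\infty$ bounds gives the decay of all derivatives of $u$, and $v_x=u_y$ gives that of $v$.

Finally, \eqref{eq:sys} shows that $\int_\T(u_{xx}+3u^2-cu)\,dy$ is constant, hence zero. Integrating in $x$ we obtain \eqref{eq:mean}.
\end{proof}

Next we recall the Lax pair. Given smooth real $u,v$ with $v_x=u_y$, let
\[
\cA=\partial_y-i(\partial_x^2+u),\qquad \cB=\partial_x^3+q_1\partial_x+q_0,\qquad q_1=\tfrac32u-\kappa^2,\quad q_0=\tfrac34(u_x-iv).
\]
A direct computation gives
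\begin{equation}\label{eq:comm}
\cA\cB-\cB\cA=\tfrac i4\left((u_{xx}+3u^2-cu)_x-3v_y\right).
\end{equation}
Primes on functions of $(x,y)$ will denote $x$-derivatives. Since $q_0+\bar q_0=q_1'$, we have the Lagrange identity
\begin{equation}\label{eq:lagr}
[f,g]'=(\cB f)\bar g+f\,\overline{\cB g},\qquad [f,g]:=f''\bar g-f'\bar g'+f\bar g''+q_1f\bar g .
\end{equation}

Let $u$ be a travelling wave and $\lambda\in\C$. We denote by $V_\lambda$ the space of solutions on $\R^2$ of
\[
\cA\psi=0,\qquad \cB\psi=\lambda\psi .
\]
For $Y=(\psi,\psi',\psi'')$ these equations take the form $Y_x=UY$, $Y_y=VY$, and this system is compatible by \eqref{eq:comm}. Hence every solution of $\cB\psi=\lambda\psi$ on the line $y=0$ extends to a unique element of $V_\lambda$. As $|x|\to\infty$, $U$ and $V$ converge exponentially to the constant matrices that correspond to $u=v=0$. In that case $e_z\in V_{\ell(z)}$, where
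\[
\ell(z)=z^3-\kappa^2z .
\]

\begin{lemma}\label{lem:lead}
Let $Y\not\equiv0$ solve $Y_x=UY$, $Y_y=VY$ on $\R^2$. Assume that $U-U_0$ and $V-V_0$ are $O(e^{-\eta|x|})$, where $U_0,V_0$ are constant commuting matrices. Then there are $\alpha_\pm\in\R$, $\eta'>0$ and nonzero solutions $Y_\pm$ of the constant system, involving only eigenvalues of $U_0$ with real part $\alpha_\pm$, such that
\[
Y-Y_\pm=O\big(e^{\alpha_\pm x-\eta'|x|}\big)\qquad\text{as }x\to\pm\infty,\text{ locally uniformly in }y .
\]
\end{lemma}
\begin{proof}
Consider $x\to+\infty$ and $y=0$. Let $\alpha$ be the infimum of the $\gamma$ such that $Y=O(e^{\gamma x})$. It is finite, because $|Y_x|\le C|Y|$. Take $\gamma\in(\alpha-\eta,\alpha)$ such that no eigenvalue of $U_0$ has real part in $[\gamma,\alpha)$. Treating $(U-U_0)Y$ as a source, variation of constants gives $Y=e^{xU_0}Y_0+O(e^{\gamma x})$. We may drop from $Y_0$ the modes with real part below $\gamma$. By the definition of $\alpha$, what remains is nonzero and involves only the real part $\alpha$. For other values of $y$ we use $Y(x,y)=(e^{yV_0}+O(e^{-\eta|x|}))Y(x,0)$.
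\end{proof}

We call $\alpha_\pm$ the \emph{exponents} and $Y_\pm$ the \emph{leading terms} of $Y$. The leading terms are unique, and they inherit any linear relation with constant coefficients between $Y(x,y+2\pi)$ and $Y(x,y)$.

We close with some properties of $a_n$ and $b_n$, for $n\ge1$. By definition,
\[
a_n-b_n=\delta_n,\qquad a_n^2-b_n^2=n,\qquad a_n^2+a_nb_n+b_n^2=\kappa^2 .
\]
It follows that, with $z_0=\kappa/\sqrt3$,
\begin{equation}\label{eq:ab}
0<b_n<z_0<a_n<\kappa<a_n+b_n,\qquad \ell'(b_n)<0<\ell'(a_n).
\end{equation}
Moreover $\delta_n$ and $a_n$ are strictly increasing in $n\ge1$, and $b_n$ is strictly decreasing. For every $j\in\cN_c$, the roots of $\ell(z)=\lambda_j:=\ell(a_j)$ are $a_j$, $b_j$ and $-a_j-b_j$. Note that $\lambda_0=0$.

\section{Proof of Theorem \ref{thm:main}, part \ref{main1}}\label{sec:exist}

In this section we prove the compactness of minimizing sequences. We first record some properties of $K_\rho$.

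\begin{lemma}\label{lem:K}
The map $\rho\mapsto K_\rho$ is finite, negative and locally Lipschitz on $(0,\infty)$, and it tends to $K_0:=0$ as $\rho\to0$. Moreover $K_{t\rho}\le t^3K_\rho$ for $t\ge1$.
\end{lemma}
\begin{proof}
For $u\in S_\rho$ and $\tau=D(u)/\rho^2$, \eqref{eq:GN} gives
\begin{equation}\label{eq:lower}
E(u)\ge\rho^2\left(\tau-C\rho(1+2\tau)^{3/4}\right).
\end{equation}
So $K_\rho$ is finite, and $\liminf_{\rho\to0}K_\rho\ge0$. It is negative because $E(Q_c)=-\frac{2\pi}5c^{5/2}$ and $\|Q_c\|_2$ takes all positive values. The function $K_\rho/\rho^2=\inf_{S_1}\left(D(u)-\rho\int u^3\right)$ is concave, hence locally Lipschitz. Finally, $E(tu)\le t^3E(u)$ for $t\ge1$.
\end{proof}

Let $\|u_j\|_2\to\rho$ and $E(u_j)\to K_\rho$. The sequence is bounded in $X$ by \eqref{eq:lower}, and $\liminf\int u_j^3\ge-K_\rho>0$. The quantity $N(u)^2$ is equivalent to $\int_\R(\|u_x\|_{L^2(\T)}^2+\|u\|_{H^{1/2}(\T)}^2)\,dx$, which is local in $x$. So we can localize \eqref{eq:GN} to unit cylinders by cut-off functions, as in \cite{PVY}, and sum. This gives
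\[
\int|u_j|^3\le C\,N(u_j)^2\,\sup_{i\in\Z}\|u_j\|_{L^3([i,i+1]\times\T)} .
\]
The embedding of $X$ in $L^3_{\mathrm{loc}}$ is compact, because $X\subset H^{1/2}\cap L^4$. Hence, up to translations and subsequences, $u_j\rightharpoonup u\ne0$ in $X$.

Let $r_j=u_j-u$, $\rho_1=\|u\|_2$ and $\rho_2=\lim\|r_j\|_2$, so that $\rho_1^2+\rho_2^2=\rho^2$. By local compactness $\int u^2r_j$ and $\int ur_j^2$ tend to $0$. Therefore $E(u_j)=E(u)+E(r_j)+o(1)$, and Lemma \ref{lem:K} gives
\[
K_\rho\ge K_{\rho_1}+K_{\rho_2}\ge\frac{\rho_1^3+\rho_2^3}{\rho^3}\,K_\rho .
\]
Since $K_\rho<0$ and $\rho_1>0$, this forces $\rho_2=0$. Then $r_j\to0$ in $L^3$, and $K_\rho=E(u)+\lim D(r_j)$ with $u\in S_\rho$. So $u$ is a minimizer and $u_j\to u$ in $X$.

\section{Computation of the transmission coefficient}\label{sec:T}

In this section $u$ is a fixed travelling wave. We associate with it an analytic function $T$, and we show that $T$ is rational.

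We first order the three roots of $\ell(\zeta)=\lambda$, counted with multiplicity. Any two of them satisfy $z^2+z\zeta+\zeta^2=\kappa^2$. Taking real and imaginary parts, we see that two roots have the same real part exactly when they are $p\pm iq$, with $3p^2-q^2=\kappa^2$. The third root is then $-2p$. The hyperbola $3p^2-q^2=\kappa^2$ divides $\C$ into three open regions
\[
\Pi_+\ni\kappa,\qquad\Pi_0\ni0,\qquad\Pi_-\ni-\kappa .
\]
In these regions $z$ is, respectively, the root of $\ell(\zeta)=\ell(z)$ with largest, intermediate and smallest real part. The vertex of $\partial\Pi_+$ is $z_0$.

Let $G_z$ solve $G'''-\kappa^2G'=\ell(z)G$, with $G(0)=G'(0)=0$ and $G''(0)=1$. When the roots $\zeta$ are distinct, $G_z(t)=\sum_\zeta e^{\zeta t}/\ell'(\zeta)$. On the line $y=0$, consider the Volterra equation
\begin{equation}\label{eq:volt}
f_z(x)=1+\int_{-\infty}^xe^{-z(x-s)}\left(-\tfrac32G_z'(x-s)u(s)+\tfrac34G_z(x-s)(u_x+iv)(s)\right)f_z(s)\,ds .
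\end{equation}
For $z$ in a neighbourhood of $\overline{\Pi_+}$, both $e^{-zt}G_z(t)$ and $e^{-zt}G_z'(t)$ are $O(e^{\eta t/2})$ for $t\ge0$, locally uniformly in $z$. The equation for $e^{-\eta\max(x,0)/2}f_z$ then has a kernel bounded by $Ce^{-\eta|s|/2}$. Hence \eqref{eq:volt} is solved by iteration, and $f_z$ is analytic in $z$. We define
\[
T(z)=1+\frac1{\ell'(z)}\int_\R\left(-\tfrac32zu+\tfrac34(u_x+iv)\right)f_z\,ds .
\]
This function is analytic near $\overline{\Pi_+}$, except for a possible pole at $z_0$.

Since $\cB\psi=\psi'''-\kappa^2\psi'+\frac32(u\psi)'-\frac34(u_x+iv)\psi$, the function $e^{zx}f_z$ solves $\cB\psi=\ell(z)\psi$. Let $\varphi_z\in V_{\ell(z)}$ be its extension to $\R^2$, which is analytic in $z$.

\begin{lemma}\label{lem:jost}
Let $z\in\overline{\Pi_+}$.
\begin{enumerate}
\item $\varphi_z$ is the only element of $V_{\ell(z)}$ with leading term $e_z$ at $-\infty$, and
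\begin{equation}\label{eq:floq}
\varphi_z(x,y+2\pi)=e^{2\pi iz^2}\varphi_z(x,y).
\end{equation}
\item As $x\to+\infty$, $f_z(x)\to T(z)$ locally uniformly in $\Pi_+$. The limit also holds for $z\in\partial\Pi_+\setminus\{z_0\}$.
\item As $z\to\infty$ in $\overline{\Pi_+}$,
\begin{equation}\label{eq:large}
T(z)=1-\frac1{2z}\int_\R u(x,0)\,dx+O(|z|^{-2}).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:volt}, $f_z\to1$ at $-\infty$. If two distinct elements had the leading term $e_z$, their difference would have an exponent larger than $\re z$, and there is no such root. Uniqueness implies \eqref{eq:floq}.

For $z\in\Pi_+$, the functions $e^{-zt}G_z(t)$ and $e^{-zt}G'_z(t)$ are bounded and tend to $1/\ell'(z)$ and $z/\ell'(z)$. Dominated convergence gives the limit of $f_z$. For $z\in\partial\Pi_+\setminus\{z_0\}$ the root $\bar z$ also contributes, so that
\[
f_z=T(z)+re^{(\bar z-z)x}+o(1)\qquad\text{for some }r\in\C .
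\]
If $r\neq0$, the leading term of $\varphi_z$ at $+\infty$ is $T(z)e_z+re_{\bar z}$. This contradicts \eqref{eq:floq}, because $z^2$ is not real and so $|e^{2\pi iz^2}|\ne|e^{2\pi i\bar z^2}|$.

Finally, for large $z\in\overline{\Pi_+}$ we have $|e^{-zt}G_z^{(j)}(t)|\le C|z|^{j-2}$, $j=0,1$. Hence $f_z=1+O(|z|^{-1})$ uniformly in $x$, and \eqref{eq:large} follows.
\end{proof}

The periodicity in $y$ leaves only finitely many possible zeros for $T$.

\begin{lemma}\label{lem:zeros}
Every zero of $T$ in $\Pi_+$ is one of the points $a_j$, $j\in\cN_c$. At such a zero, the leading term of $\varphi_{a_j}$ at $+\infty$ is a multiple of $e_{-\kappa}$ if $j=0$, and of $e_{b_j}$ if $j\ge1$.
\end{lemma}
\begin{proof}
Let $T(z)=0$ and $\varphi=\varphi_z$. The exponent $\alpha$ of $\varphi$ at $+\infty$ is smaller than $\re z$. By \eqref{eq:floq} there is a root $\zeta$ with $\re\zeta=\alpha$ and $n:=z^2-\zeta^2\in\Z$. We distinguish three cases.

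\emph{Case $\alpha<0$.} Then $\varphi$ decays at both ends, and \eqref{eq:lagr} gives $\re\ell(z)=0$. Since $\cA\varphi=0$, the integral $\int_\R|\varphi|^2dx$ does not depend on $y$. By \eqref{eq:floq}, $z^2$ is real, hence so are $z$ and $\ell(z)$. Thus $\ell(z)=0$, $z=\kappa$ and $\zeta=-\kappa$.

\emph{Case $\alpha=0$.} Then $\ell(z)=\ell(\zeta)$ is purely imaginary, while $z^2=n+\zeta^2$ is real. Again $z=\kappa$, and now $\zeta=0$, so that $\varphi$ tends to a constant $\beta\ne0$ at $+\infty$. By \eqref{eq:lagr}, $[\varphi,\varphi]$ is independent of $x$. But it tends to $0$ at $-\infty$ and to $-\kappa^2|\beta|^2$ at $+\infty$. So this case does not occur.

\emph{Case $\alpha>0$.} The roots add up to zero, so $\zeta$ is the only one with real part $\alpha$. The numbers $d=z-\zeta$ and $s=z+\zeta$ satisfy
\[
ds=n,\qquad d^2+3s^2=c,\qquad \re s>\re d>0 .
\]
Thus $d^2$ and $3s^2$ are the roots of $t^2-ct+3n^2=0$. If they were not real, we would have $\sqrt3\,s=\bar d$, against $\re s>\re d$. So they are real and nonnegative, and $s>d>0$. It follows that $d<\kappa$, $n\ge1$ and $c-4n=(s-d)(3s-d)>0$. Therefore $n\in\cN_c$, $d=\delta_n$, $z=a_n$ and $\zeta=b_n$.
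\end{proof}

\begin{lemma}\label{lem:simple}
The zeros of $T$ in $\Pi_+$ are simple.
\end{lemma}
\begin{proof}
Assume that $T(a)=T'(a)=0$, with $a=a_j$. Let $\varphi=\varphi_a$ and $\psi=\partial_z\varphi_z|_{z=a}$. Differentiating in $z$ the system for $Y$, we see that Lemma \ref{lem:lead} applies to the pair $(\varphi,\psi)$, with the same roots. By Lemma \ref{lem:jost} and Cauchy's formula, $e^{-ax}\psi(x,0)\to T'(a)=0$ at $+\infty$. So the exponent of the pair at $+\infty$ is smaller than $a$. At $-\infty$ it equals $a$, since $\psi(x,0)=O(|x|e^{ax})$ there.

If $j=0$, then $\cB\varphi=0$ and $\cB\psi=\ell'(\kappa)\varphi$, whence $[\psi,\varphi]'=2\kappa^2|\varphi|^2$. But $[\psi,\varphi]$ tends to $0$ at both ends, because $\varphi$ has exponent $-\kappa$ at $+\infty$. This is a contradiction.

If $j\ge1$, the exponent of the pair at $+\infty$ is $b=b_j$. Let $\zeta(z)$ be the root close to $b$, so that $\zeta'(a)=\ell'(a)/\ell'(b)<0$ by \eqref{eq:ab}. The leading terms are
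\[
\varphi_+=\beta e_b,\qquad\psi_+=\beta\zeta'(a)(x+2iby)e_b+\beta'e_b,\qquad\text{with }\beta\ne0 .
\]
Let $\omega=e^{2\pi ia^2}=e^{2\pi ib^2}$. Then $\psi_+(x,y+2\pi)=\omega(\psi_++4\pi ib\zeta'(a)\varphi_+)$. On the other hand, differentiating \eqref{eq:floq} gives $\psi(x,y+2\pi)=\omega(\psi+4\pi ia\varphi)$. Hence $a=b\zeta'(a)<0$, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:boundary}
$T$ has neither zeros nor poles on $\partial\Pi_+$, and
\begin{equation}\label{eq:funct}
T(z)T(\bar z)=\overline{T(2\re z)}\qquad\text{for }z\in\partial\Pi_+ .
\end{equation}
\end{lemma}
\begin{proof}
Let $z=p+iq\in\partial\Pi_+$, with $q\ne0$, and $\lambda=\ell(z)=\ell(\bar z)=-\ell(2p)\in\R$. On the line $y=0$, the Wronskian $\mathcal W=\varphi_z\varphi_{\bar z}'-\varphi_z'\varphi_{\bar z}$ solves
\[
\mathcal W'''+(q_1\mathcal W)'-(q_0-\lambda)\mathcal W=0 .
\]
Since $q_1'-q_0=\bar q_0$, this says that $\cB\overline{\mathcal W}=\ell(2p)\overline{\mathcal W}$. By Lemmas \ref{lem:lead} and \ref{lem:jost}, $e^{-2px}\mathcal W/(\bar z-z)$ tends to $1$ at $-\infty$ and to $T(z)T(\bar z)$ at $+\infty$. Since $2p\in\Pi_+$, uniqueness gives $\overline{\mathcal W}=(z-\bar z)\varphi_{2p}$, and \eqref{eq:funct} follows for $z\ne z_0$.

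Now $2p\ge2z_0>\kappa$, so $T(2p)\neq0$ by Lemma \ref{lem:zeros}. Hence $T(z)\ne0$. Letting $z\to z_0$, we see that $z_0$ is neither a zero nor a pole.
\end{proof}

\begin{proposition}\label{prop:T}
Let $J=\{j\in\cN_c:T(a_j)=0\}$. Then
\begin{equation}\label{eq:rational}
T(z)=\prod_{j\in J}\frac{(z-a_j)(z+b_j)}{(z+a_j)(z-b_j)},
\qquad\text{and}\qquad
\int_\R u(x,y)\,dx=4\sum_{j\in J}\delta_j\quad\text{for every }y .
\end{equation}
\end{proposition}
\begin{proof}
For $z\in\Pi_0$, let $z_\pm(z)\in\Pi_\pm$ be the other two roots. They are analytic in $z$, with nonzero derivatives $\ell'(z)/\ell'(z_\pm)$. Define
\[
F(z)=T(z)\ \text{ in }\overline{\Pi_+},\qquad
F(z)=\frac1{\overline{T(-\bar z)}}\ \text{ in }\overline{\Pi_-},\qquad
F(z)=\frac{\overline{T(-\overline{z_-})}}{T(z_+)}\ \text{ in }\Pi_0 .
\]
If $z\in\Pi_0$ tends to $z^*\in\partial\Pi_+$, then $z_+\to\overline{z^*}$ and $z_-\to-2\re z^*$. So $F$ is continuous across $\partial\Pi_+$, by Lemma \ref{lem:boundary}. The symmetry $F(z)\overline{F(-\bar z)}=1$ gives continuity across $\partial\Pi_-$. By Morera's theorem $F$ is meromorphic in $\C$. By \eqref{eq:large} it tends to $1$ at infinity, so it is rational.

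Its zeros and poles are read from Lemmas \ref{lem:zeros} and \ref{lem:simple}. In $\Pi_+\cup\Pi_-$, each $j\in J$ gives a simple zero at $a_j$ and a simple pole at $-a_j$. In $\Pi_0$ it gives a simple pole at $b_j$ and a simple zero at $-b_j$, which cancel if $j=0$. This proves the formula for $T$. Comparing it with \eqref{eq:large}, we obtain the second formula for $y=0$. Since $u_y=v_x$, the integral does not depend on $y$.
\end{proof}

\section{Proof of Theorem \ref{thm:class}}\label{sec:class}

We now remove all the zeros of $T$ at once, by a binary Darboux transformation. The next lemma is classical \cite{MS}; we prove it in the form we need. A star denotes the conjugate transpose.

\begin{lemma}\label{lem:darboux}
Let $u,v$ be smooth and real, with $v_x=u_y$. Let $\varphi$ be a column vector, nonzero on a dense set, such that $\cA\varphi=0$ and $\cB\varphi=\Lambda\varphi$, where $\Lambda$ is a constant real diagonal matrix. Let $\Omega$ be an invertible Hermitian matrix function satisfying
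\begin{equation}\label{eq:Omega}
\begin{gathered}
\Omega_x=\varphi\varphi^*,\qquad \Omega_y=i(\varphi'\varphi^*-\varphi\varphi'^*),\\
\Lambda\Omega+\Omega\Lambda=\varphi''\varphi^*-\varphi'\varphi'^*+\varphi\varphi''^*+q_1\varphi\varphi^* .
\end{gathered}
\end{equation}
Set
\[
w=\partial_x\log|\det\Omega|,\qquad\tilde u=u+2w_x,\qquad\tilde v=v+2w_y,\qquad\chi=\Omega^{-1}\varphi .
\]
Then $(\tilde u,\tilde v)$ solves \eqref{eq:sys}, and the corresponding operators satisfy $\tilde\cA\chi=0$ and $\tilde\cB\chi=-\Lambda\chi$.
\end{lemma}
\begin{proof}
Let $p_k=\Omega^{-1}\varphi^{(k)}$ and $s_{jk}=\varphi^{(j)*}p_k=\overline{s_{kj}}$. Then $p_0=\chi$, $s_{00}=w$, and
\[
p_k'=p_{k+1}-s_{0k}p_0,\qquad s_{jk}'=s_{j+1,k}+s_{j,k+1}-s_{j0}s_{0k}.
\]
With $I=\im s_{01}$, this gives
\[
s_{01}=\tfrac12(w'+w^2)+iI,\qquad s_{02}-s_{20}=2i(I'+wI).
\]
Moreover $\partial_y\log|\det\Omega|=i(s_{01}-s_{10})=-2I$, so that $w_y=-2I'$. Setting $g=\frac12w^2-\frac32w'-iI$, we compute
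\begin{align*}
\chi'&=p_1-wp_0,\qquad\qquad \chi''=p_2-wp_1+gp_0,\\
\chi'''&=p_3-wp_2+(g-w')p_1+(g'-wg-s_{02}+ws_{01})p_0 .
\end{align*}
Note that $s_{10}-g=2w'$. The formula for $\Omega_y$ and $\cA\varphi=0$ give
\[
-i\chi_y=p_2-wp_1+(u+s_{10})p_0=\chi''+(u+2w')\chi,
\]
that is, $\tilde\cA\chi=0$.

Next, multiply the last identity in \eqref{eq:Omega} by $\Omega^{-1}$ on the left and by $\chi$ on the right. Since $\Omega^{-1}\Lambda\varphi=p_3+q_1p_1+q_0p_0$, we get
\[
p_3-wp_2=-\Lambda\chi-(q_1+s_{10})p_1+(s_{20}+q_1w-q_0)p_0 .
\]
We substitute this in $\chi'''$ and use $p_1=\chi'+w\chi$. The result is $\chi'''+(q_1+3w')\chi'+\gamma\chi=-\Lambda\chi$, where
\[
\gamma=q_0+3ww'-g'+wg+s_{02}-s_{20}-ws_{01}=q_0+\tfrac32w''+3iI'=\tfrac34(\tilde u_x-i\tilde v).
\]
Thus $\tilde\cB\chi=-\Lambda\chi$. Finally $\tilde v_x=\tilde u_y$, and the commutator of $\tilde\cA$ and $\tilde\cB$ annihilates $\chi$. So \eqref{eq:sys} follows from \eqref{eq:comm}.
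\end{proof}

Below we use that a matrix $\left(1/(t_j+t_k)\right)_{j,k}$ is positive definite when the $t_j$ are positive and distinct. Indeed, it is the Gram matrix of the functions $e^{-t_js}$ in $L^2(0,\infty)$.

\medskip
\emph{Step 1: the functions in the statement are travelling waves.} The $\chi_j$ in \eqref{eq:Theta} have different decay rates at $+\infty$, so $\Theta$ is positive definite. We apply Lemma \ref{lem:darboux} with
\[
u=v=0,\qquad\varphi=(\chi_j)_{j\in J},\qquad\Lambda=\diag(-\lambda_j),\qquad\Omega=-\Theta .
\]
The identities \eqref{eq:Omega} follow by integrating from $+\infty$ the equation $(\varphi\varphi^*)_y=i(\varphi'\varphi^*-\varphi\varphi'^*)'$ and \eqref{eq:lagr}; note that $\Lambda P_0=0$. Hence $2\partial_x^2\log\det\Theta$ and $2\partial_x\partial_y\log\det\Theta$ solve \eqref{eq:sys}. They are periodic in $y$, because $a_n^2-b_n^2\in\Z$ implies that the shift $y\mapsto y+2\pi$ conjugates $\Theta$ by a diagonal unitary matrix.

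Write $\Theta=\Delta_\pm M_\pm\Delta_\pm^*$ with $\Delta_\pm$ diagonal. We take for $\Delta_-$ the entries $\chi_0$ and $e_{-a_n}$, and for $\Delta_+$ the entries $1$ and $\beta_ne_{-b_n}$. As $x\to-\infty$, $M_-$ tends to $\left(1/(a_j+a_k)\right)$. As $x\to+\infty$, $M_+$ tends to the matrix with diagonal blocks $1$ and $\left(1/(b_n+b_m)\right)$. The convergence is exponential, with all derivatives. So $2\partial_x^2\log\det\Theta$ belongs to $X$, and its integral in $x$ is $4\sum_J(a_j-b_j)$. Formula \eqref{eq:mass} now follows from \eqref{eq:mean}.

\medskip
\emph{Step 2: the transform of a travelling wave vanishes.} Let $u\ne0$ be a travelling wave, and let $J$ be as in Proposition \ref{prop:T}. By \eqref{eq:mean} and \eqref{eq:rational}, $J\neq\emptyset$. Set
\[
\varphi=(\varphi_{a_j})_{j\in J},\qquad\Lambda=\diag(\lambda_j),\qquad\Omega=\int_{-\infty}^x\varphi\varphi^*\,ds .
\]
The matrix $\Omega$ is positive definite, and it satisfies \eqref{eq:Omega} by integration from $-\infty$. By \eqref{eq:floq}, $\det\Omega$ is periodic in $y$.

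Write $\Omega=\Delta_\pm M_\pm\Delta_\pm^*$, where now $\Delta_-=\diag(e_{a_j})$. The entries of $\Delta_+$ are $1$ for $j=0$ and, for $n\ge1$, the leading term of $\varphi_{a_n}$ at $+\infty$, which is a multiple of $e_{b_n}$. By Lemmas \ref{lem:jost} and \ref{lem:zeros}, $M_-\to\left(1/(a_j+a_k)\right)$ at $-\infty$. At $+\infty$, $M_+$ tends to the matrix with diagonal blocks
\[
\gamma_0=\int_\R|\varphi_\kappa|^2dx\qquad\text{and}\qquad\left(1/(b_n+b_m)\right),
\]
the first block being present only if $0\in J$. Here we used that the entries $\Omega_{0n}$ are bounded, since $b_n<\kappa$. The convergence is exponential with all $x$-derivatives, as one sees by differentiating $\cB\varphi=\Lambda\varphi$.

Hence $w\to2\sum_Ja_j$ at $-\infty$ and $w\to2\sum_Jb_j$ at $+\infty$, and $\tilde u$ decays exponentially with its $x$-derivatives. By \eqref{eq:rational},
\[
\int_\R\tilde u\,dx=\int_\R u\,dx-4\sum_{j\in J}\delta_j=0 .
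\]
The pair $(\tilde u,\tilde v)$ is periodic in $y$ and solves \eqref{eq:sys}, so the proof of \eqref{eq:mean} applies to it. We conclude that $\tilde u=0$. Then $\tilde v$ is constant by \eqref{eq:sys}. It has zero mean in $y$, like $v$ and $w_y$, so $\tilde v=0$.

\medskip
\emph{Step 3: reconstruction.} By Lemma \ref{lem:darboux} and Step 2, the $j$-th component $\chi_j$ of $\chi=\Omega^{-1}\varphi$ is a linear combination of $e_{-a_j}$, $e_{-b_j}$ and $e_{a_j+b_j}$. We have $(\Omega^{-1})_x=-\chi\chi^*$, and $\Omega^{-1}\to\gamma_0^{-1}P_0$ at $+\infty$. Therefore
\[
\Omega^{-1}=\gamma_0^{-1}P_0+\int_x^\infty\chi\chi^*\,ds .
\]
The convergence of this integral excludes $e_{a_j+b_j}$, and also $e_{-b_0}=1$.

By Step 2, $(\Omega^{-1})_{jj}$ is comparable to $e^{-2a_jx}$ at $-\infty$ and, if $j\ge1$, to $e^{-2b_jx}$ at $+\infty$. So the remaining coefficients of $\chi_j$ are nonzero. After multiplying rows and columns by constants, $\Omega^{-1}$ becomes a matrix $\Theta$ as in \eqref{eq:Theta}. Since $u=-2w_x=2\partial_x^2\log\det\Omega^{-1}$, the classification is proved.

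\medskip
It remains to look at the simplest choices of $J$. For $J=\{0\}$ we have $\Theta=1+|\beta_0|^2e^{-2\kappa x}/(2\kappa)$, which gives the translates of $Q_c$. This is the only possibility when $c\le4$, and the proof of the theorem is complete. For $J=\{1\}$, dropping the index,
\[
\Theta=\frac{e^{-2ax}}{2a}+\frac{2e^{-(a+b)x}}{a+b}\re(\bar\beta e^{iy})+\frac{|\beta|^2e^{-2bx}}{2b}.
\]
Since $4ab/(a+b)^2=1-\delta_1^4$, this gives the translates of $Z_c$. As $\delta_1<\delta_j$ for all $j\ne1$, formula \eqref{eq:mass} has the following consequence.

\begin{corollary}\label{coro:least}
Every nonzero travelling wave with speed $c$ satisfies $\|u\|_2\ge\rho(c)$, with equality only for the translates of $W_c$.
\end{corollary}

\section{Proof of Theorem \ref{thm:main}, parts \ref{main2} and \ref{main3}, and of Corollary \ref{coro:stab}}\label{sec:ident}

Corollary \ref{coro:least} concerns the mass and not the energy. In this section we turn it into a differential inequality for $K_\rho$.

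Let $L_\rho=E(W_{c(\rho)})\ge K_\rho$. The curve $c\mapsto W_c$ is continuous in $X$, and of class $C^1$ for $c\ne4$. Since $W_c$ is a critical point of $E+\frac c2\|\cdot\|_2^2$, the function $L$ is of class $C^1$ on $(0,\infty)$, with
\begin{equation}\label{eq:L}
\frac{dL_\rho}{d\rho}=-c(\rho)\rho,\qquad \lim_{\rho\to0}L_\rho=0 .
\end{equation}
For $c>4$ this reads $dL/d\delta=-4\pi(2+\delta^4-3\delta^{-4})$, and $L=-64\pi/5$ at $\delta=1$. So $L_\rho$ is given by the formulas in the statement of the theorem.

Let $u$ be a minimizer for $K_\rho$. It is a critical point of $E+\frac c2\|\cdot\|_2^2$ for some multiplier $c$. Testing the equation with $u$, we find
\[
c\rho^2=D(u)-3E(u)>0,
\]
so $u$ is a travelling wave. By Corollary \ref{coro:least} we have $\rho\ge\rho(c)$, that is, $c\le c(\rho)$. Moreover $K_{t\rho}\le E(tu)$ for all $t>0$, with equality at $t=1$. Hence, whenever $K$ is differentiable at $\rho$,
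\begin{equation}\label{eq:K'}
\frac{dK_\rho}{d\rho}=-c\rho\ge-c(\rho)\rho=\frac{dL_\rho}{d\rho}.
\end{equation}
By Lemma \ref{lem:K} we can integrate from $0$, obtaining $K_\rho\ge L_\rho$. Thus $K=L$, and $W_{c(\rho)}$ is a minimizer.

In particular $K$ is differentiable everywhere, and \eqref{eq:K'} holds with equality. So every minimizer has speed $c(\rho)$, and it is a translate of $W_{c(\rho)}$ by the equality case of Corollary \ref{coro:least}. Since $\rho(4)=\rtr$, Theorem \ref{thm:main} follows.

For Corollary \ref{coro:stab} we use the argument of Cazenave and Lions \cite{CL}. Let $u_j(0)\to W_c$ in $X$, and let $t_j$ be arbitrary times. By the conservation laws, $\|u_j(t_j)\|_2\to\rho(c)$ and $E(u_j(t_j))\to K_{\rho(c)}$. By Theorem \ref{thm:main}, the distance in $X$ from $u_j(t_j)$ to the set of translates of $W_c$ tends to $0$.

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

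In this section we work on $\R\times\T^2$. Let us first check that the bound on $D_\nu$ cannot be dropped. Take $u\in S_\rho$ with $\int u^3>0$, equal to the $x$-derivative of a smooth function supported near the origin. For $s\ge1$ the functions $u_s=s^{5/2}u(sx,s^2y_1,s^2y_2)$ belong to $S_\rho$, and
\[
E_\nu(u_s)=s^2D_\nu(u)-s^{5/2}\int u^3\to-\infty\qquad\text{as }s\to\infty .
\]

Fix $R>0$. Since $E(W_c)<0$, by \eqref{eq:lower} there is $t^*$ such that
\begin{equation}\label{eq:inside}
D(W_{c(\rho)})<t^*\rho^2\qquad\text{for all }\rho\le R .
\end{equation}
Thus $W_{c(\rho)}(x,y_1)$ is admissible, and $m_{\rho,\nu}\le K_\rho$ for every $\nu$. Given $u\in X$, we write $u=u^0+u^\perp$, where $u^0$ is the mean of $u$ in $y_2$.

\begin{lemma}\label{lem:split}
There is $\nu^*\ge1$ such that, if $\nu\ge\nu^*$, $\rho\le R$, $u\in S_\rho$ and $D_\nu(u)\le t^*\rho^2$, then
\[
E_\nu(u)\ge E(u^0)+\tfrac12D_\nu(u^\perp)\ge K_\rho+\tfrac12D_\nu(u^\perp).
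\]
\end{lemma}
\begin{proof}
We have $D_\nu(u)=D(u^0)+D_\nu(u^\perp)$. On the frequencies $n_2\ne0$, the symbol of $D_\nu$ is at least $\frac12\xi^2+\frac32\nu\xi^{-2}\ge\sqrt{3\nu}$. Hence
\begin{equation}\label{eq:gap}
\|u^\perp\|_2^2\le(3\nu)^{-1/2}D_\nu(u^\perp).
\end{equation}
For $\nu\ge1$, inequality \eqref{eq:GN} with $k=2$, $q=3$ and $\theta=\frac56$ then gives
\[
\|u^\perp\|_3^2\le C\nu^{-1/12}D_\nu(u^\perp).
\]
The bound on $D_\nu(u)$ implies that $\|u^0\|_3+\|u^\perp\|_3\le C(R,t^*)$. Since $\int(u^0)^2u^\perp=0$,
\[
\int u^3-\int(u^0)^3=\int(3u^0+u^\perp)(u^\perp)^2\le C(R,t^*)\,\nu^{-1/12}D_\nu(u^\perp).
\]
This proves the first inequality for large $\nu$. The second one holds because $\|u^0\|_2\le\rho$ and $K$ is decreasing, by Lemma \ref{lem:K}.
\end{proof}

The lemma shows that $m_{\rho,\nu}=K_\rho$. Now let $u_j\in S_\rho$ satisfy $D_\nu(u_j)\le t^*\rho^2$ and $E_\nu(u_j)\to K_\rho$. By the lemma and \eqref{eq:gap}, $u_j^\perp\to0$ in $X$. Consequently $\|u_j^0\|_2\to\rho$ and $E(u_j^0)\to K_\rho$. By Theorem \ref{thm:main}, $u_j\to W_{c(\rho)}$ in $X$, up to translations and subsequences. This gives the compactness and identifies the minimizers. Finally, by \eqref{eq:inside} such a sequence cannot lie on $\{D_\nu=t^*\rho^2\}$. So the infimum of $E_\nu$ on that set is strictly larger than $K_\rho$, and the proof is complete.

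\begin{thebibliography}{99}

\bibitem{BL} J.~L. Bona and Y.~A. Li. Decay and analyticity of solitary waves. \emph{J. Math. Pures Appl.} 76 (1997).

\bibitem{CL} T.~Cazenave and P.-L. Lions. Orbital stability of standing waves for some nonlinear Schr\"odinger equations. \emph{Comm. Math. Phys.} 85 (1982).

\bibitem{DTT} P.~Deift, C.~Tomei and E.~Trubowitz. Inverse scattering and the Boussinesq equation. \emph{Comm. Pure Appl. Math.} 35 (1982).

\bibitem{LGZZ} C.~Lester, A.~Gelash, D.~Zakharov and V.~Zakharov. Lump chains in the KP-I equation. \emph{Stud. Appl. Math.} 147 (2021).

\bibitem{LW} Y.~Liu and J.~Wei. Nondegeneracy, Morse index and orbital stability of the KP-I lump solution. \emph{Arch. Ration. Mech. Anal.} 234 (2019).

\bibitem{LWY} Y.~Liu, J.~Wei and W.~Yang. Uniqueness of lump solution to the KP-I equation. \emph{Proc. Lond. Math. Soc.} (2024).

\bibitem{MS} V.~B. Matveev and M.~A. Salle. \emph{Darboux Transformations and Solitons}. Springer, 1991.

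\bibitem{PVY} D.~Pierotti, G.~Verzini and J.~Yu. Energy local minimizers for the nonlinear Schr\"odinger equation on product spaces. arXiv preprint, June 2025.

\bibitem{Robert} T.~Robert. Global well-posedness of partially periodic KP-I equation in the energy space and application. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

\bibitem{RT} F.~Rousset and N.~Tzvetkov. Stability and instability of the KdV solitary wave under the KP-I flow. \emph{Comm. Math. Phys.} 313 (2012).

\bibitem{TTV} S.~Terracini, N.~Tzvetkov and N.~Visciglia. The nonlinear Schr\"odinger equation ground states on product spaces. \emph{Anal. PDE} 7 (2014).

\bibitem{Yamazaki} Y.~Yamazaki. Stability of the line soliton of the Kadomtsev--Petviashvili-I equation with the critical traveling speed. \emph{Differential Integral Equations} 33 (2020).

\bibitem{Zaitsev} A.~A. Zaitsev. Formation of stationary nonlinear waves by superposition of solitons. \emph{Soviet Phys. Dokl.} 28 (1983).

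\end{thebibliography}

\end{document}
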